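\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Short Kloosterman Sums and Walfisz's Error Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 11L05, 11L07, 11N37 \\
Keywords: incomplete Kloosterman sum, Euler's function, sum of divisors, larger sieve}

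\begin{document}

\begin{abstract}
We show that an incomplete Kloosterman sum of modulus $q$ over the integers up to $N\le q$ is $o(N)$ as soon as $\log N/\log\log q\to\infty$, and that for prime moduli this condition is also necessary. The same argument applies to the phase $x/n$. It gives the error term $O(x(\log\log x)^2\log\log\log x)$ for the summatory functions of Euler's function and of the sum of divisors, where the bounds of Walfisz have a factor $(\log x)^{2/3}$. The main tool is the larger sieve, applied modulo a prime factor of the variable of summation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of Main Results}

Let $q$ be a positive integer and let $a$ be prime to $q$. Write $\e(t)=\exp(2\pi it)$, and let $\overline n$ be the inverse of $n$ modulo $q$. For $1\le N\le q$, the \emph{incomplete Kloosterman sum}
$$ S(a,q;N)=\sum_{\substack{n\le N\\ (n,q)=1}}\e\Bigl(\frac{a\overline n}{q}\Bigr) $$
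is trivially bounded by $N$. Completion and Weil's bound give $S(a,q;N)\ll_\epsilon q^{1/2+\epsilon}$, which says nothing for $N\le q^{1/2}$. The \emph{problem of short Kloosterman sums} asks how slowly $N$ may grow with $q$ if we are to have
\begin{equation}\label{Cancel}
\max_{(a,q)=1}|S(a,q;N)|=o(N).
\end{equation}

Karatsuba \cite{Ka95a,Ka95b} found a method which treats sums of this type with fewer than $q^\epsilon$ terms. It was developed by Korolev \cite{Ko00,Ko16} and by Bourgain and Garaev \cite{BG14a,BG14b}. For prime $q$ these works establish \eqref{Cancel} in a range of the shape
$$ N\ge\exp\bigl((\log q)^{2/3+\epsilon}\bigr). $$

The problem has an older archimedean counterpart, the estimation of $\sum_{n\le N}\e(x/n)$ for large real $x$. Here Vinogradov's method gives cancellation for $N\ge\exp((\log x)^{2/3+\epsilon})$, as long as $x/N$ is large. Such sums govern the error terms
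$$ R_\varphi(x)=\sum_{n\le x}\varphi(n)-\frac{3}{\pi^2}x^2,\qquad
R_\sigma(x)=\sum_{n\le x}\sigma(n)-\frac{\pi^2}{12}x^2 $$
of Euler's function and of the sum of divisors. Both are $O(x\log x)$ by elementary arguments. In 1963, Walfisz \cite{Wa63} obtained
$$ R_\varphi(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3},\qquad R_\sigma(x)\ll x(\log x)^{2/3}, $$
and Liu \cite{Li16} later lowered the exponent $4/3$ to $1/3$. In the opposite direction, Gronwall's theorem \cite{Gr13} on large values of $\sigma$ implies $R_\sigma(x)=\Omega(x\log\log x)$. Montgomery \cite{Mo87} proved $R_\varphi(x)=\Omega_\pm(x\sqrt{\log\log x})$ and conjectured $R_\varphi(x)\ll x\log\log x$.

In this paper we determine the exact range of \eqref{Cancel} for prime moduli, and we remove the power of $\log x$ from both bounds of Walfisz. We write $\log_2=\log\log$ and $\log_3=\log\log\log$, and we denote by $\cF$ the set of multiplicative functions $f$ with $|f|\le1$.

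\begin{theorem}\label{MainThm}
For every $\epsilon>0$ there is $A=A(\epsilon)$ such that the following holds for all $f\in\cF$.
\begin{itemize}
\item[(1)] If $q\ge100$, $(a,q)=1$ and $(\log q)^A\le N\le q$, then
$$ \Bigl|\sum_{\substack{n\le N\\(n,q)=1}}f(n)\,\e\Bigl(\frac{a\overline n}{q}\Bigr)\Bigr|\le\epsilon N. $$
\item[(2)] If $x\ge100$ and $\min(N,x/N)\ge(\log x)^A$, then
$$ \Bigl|\sum_{n\le N}f(n)\,\e\Bigl(\frac xn\Bigr)\Bigr|\le\epsilon N. $$
\end{itemize}
Conversely, for every $A\ge1$ there is $c(A)>0$ such that
$$ \max_{(a,q)=1}|S(a,q;N)|\ge c(A)N $$
for all sufficiently large primes $q$ and all $1\le N\le(\log q)^A$.
\end{theorem}

Thus, as $q\to\infty$ through primes, \eqref{Cancel} holds \emph{if and only if} $\log N/\log_2q\to\infty$. Granville and Soundararajan \cite{GS01} obtained the same threshold for character sums, where they derived the cancellation from the generalized Riemann hypothesis. Our argument is elementary and uses no information on zeros of $L$-functions.

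The second result is quantitative. Let $\psi(t)=t-\lfloor t\rfloor-1/2$.

\begin{theorem}\label{QuantThm}
Let $f\in\cF$. With absolute implied constants, we have
$$ \sum_{\substack{n\le N\\(n,q)=1}}f(n)\,\e\Bigl(\frac{a\overline n}{q}\Bigr)\ll N\,\frac{\log_2q\,\log_3q}{\log N} $$
for $q\ge100$, $(a,q)=1$ and $2\le N\le q$, and
$$ \Bigl|\sum_{n\le N}f(n)\,\e\Bigl(\frac xn\Bigr)\Bigr|+\Bigl|\sum_{n\le N}f(n)\,\psi\Bigl(\frac xn\Bigr)\Bigr|\ll N\,\frac{\log_2x\,\log_3x}{\log\min(N,x/N)} $$
for $x\ge100$ and $2\le N\le x/2$.
\end{theorem}

\begin{corollary}\label{WalfiszCor}
For $x\ge100$ we have
$$ |R_\varphi(x)|+|R_\sigma(x)|\ll x(\log_2x)^2\log_3x. $$
The number of $v\in\mathbb Z^4$ with $|v|^2\le x$ is $\pi^2x^2/2$ up to an error of the same size.
\end{corollary}

\begin{proof}
For $f\in\cF$, Theorem \ref{QuantThm} and partial summation give
$$ \sum_{m\le x}\frac{f(m)}m\,\psi\Bigl(\frac xm\Bigr)\ll1+\log_2x\,\log_3x\int_2^{x/2}\frac{dN}{N\log\min(N,x/N)}\ll(\log_2x)^2\log_3x. $$
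Since $\lfloor t\rfloor(\lfloor t\rfloor+1)=t^2-2t\psi(t)+O(1)$, we also have
$$ \sum_{mk\le x}f(m)k=\frac{x^2}2\sum_{m=1}^\infty\frac{f(m)}{m^2}-x\sum_{m\le x}\frac{f(m)}m\,\psi\Bigl(\frac xm\Bigr)+O(x). $$
The choices $f=\mu$ and $f=1$ give the first assertion. The second follows from Jacobi's formula $r_4(n)=8\sigma(n)-32\sigma(n/4)$, in which the last term is omitted unless $4\mid n$.
\end{proof}

\begin{remark}
Corollary \ref{WalfiszCor} does not prove Montgomery's conjecture. It exceeds the conjectured bound for $R_\varphi$, and the known lower bound for the maximal order of $R_\sigma$, by the factor $\log_2x\,\log_3x$.
\end{remark}

\subsection{Discussion of the Method}

We describe the argument for the phase $x/n$. Most integers can be written as $n=b\ell m$, where $\ell$ is a prime of size $L$, $m$ is small and $b$ is large. With $n_b=\lfloor x/b\rfloor$ we have
\begin{equation}\label{Sketch}
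\e\Bigl(\frac x{b\ell m}\Bigr)\approx\e\Bigl(\frac{n_b}{\ell m}\Bigr)=\e\Bigl(\frac{n_b\overline m}{\ell}\Bigr)\,\e\Bigl(\frac{n_b\overline\ell}{m}\Bigr).
\end{equation}
We know very little about the integers $n_b$, except that they are essentially distinct and at most $x$. But a nonzero difference $n_b-n_{b'}$ has at most $\log x/\log L$ prime factors of size $L$. Hence, on average over $\ell$, two members of \emph{any} large subfamily are congruent modulo $\ell$ with probability $O(\log x/L)$. This is the observation behind Gallagher's larger sieve \cite{Ga71}. It explains why only $\log x$, and not $x$, has to be compared with $N$.

We let $m$ run through a set $\cM$ whose least common multiple $Q$ is small, and we pass to a subfamily on which $n_b$ is constant modulo $Q$. The last factor in \eqref{Sketch} then no longer depends on $b$. The sum over $m$ becomes a trigonometric polynomial modulo $\ell$, evaluated at $n_b$. A moment of order about $\log_2x$ shows that this polynomial is large only on a set of residues too small for the $n_b$ to concentrate on. It remains to cover the integers up to $N$ by configurations of this kind.

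Several ingredients are classical. The use of H\"older's inequality together with a count of solutions of equations in reciprocals of primes is Karatsuba's \cite{Ka95a,Ka95b}. He works modulo $q$ itself, which requires moments of order at least about $\log q/\log N$, whereas we work modulo the small prime $\ell$. Extracting cancellation from the factorization of a varying modulus through the Chinese remainder theorem goes back to Hooley \cite{Ho64}. The weights in Lemma \ref{Factor} are those of Ramar\'e's identity, in the form used by Matom\"aki and Radziwi\l\l{} \cite{MR16}. The idea of pairing a multiplicative average with a bound for coincidences between the sample points is owed to Hille \cite{Hi26}, who combines Hecke averages on congruence covers with a determinant estimate to treat sparse samples on closed horocycles. No result of that paper is used here.

\begin{remark}
The multiplicative structure of the initial interval $[1,N]$ is essential. The method gives no cancellation on shifted intervals, nor in sums over primes.
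\end{remark}

\subsection{Notations and Conventions}

\noindent (1) The letters $p,p',p_i,\ell$ denote primes, and $p\parallel n$ means that $p\mid n$ and $p^2\nmid n$. Inside a fraction, a bar denotes the inverse modulo the denominator.

\noindent (2) Implied constants are absolute unless a dependence is shown by a subscript.

\noindent (3) For sets of integers, $\cA\cA'$ is the set of products $aa'$ with $a\in\cA$ and $a'\in\cA'$.

\noindent (4) For a finite set $\cM$ of positive integers and an integer $t\ge1$, we denote by $E_t(\cM)$ the number of $(m_1,\dots,m_{2t})\in\cM^{2t}$ such that
\begin{equation}\label{Recip}
\frac1{m_1}+\dots+\frac1{m_t}-\frac1{m_{t+1}}-\dots-\frac1{m_{2t}}=0.
\end{equation}

\noindent (5) We use freely Chebyshev's estimate that $(P,2P]$ contains $\asymp P/\log P$ primes for $P\ge2$, and Mertens' formula
$$ \sum_{y<p\le z}\frac1p=\log\frac{\log z}{\log y}+O\Bigl(\frac1{\log y}\Bigr),\qquad 2\le y\le z. $$

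\section{Preliminaries}

\subsection{Two Standard Estimates}

\begin{lemma}\label{Sieve}
Let $B\ge2$ and let $\cP$ be a set of primes not exceeding $B$. The number of positive integers $b\le B$ for which no $p\in\cP$ satisfies $p\parallel b$ is
$$ \ll B\exp\Bigl(-\sum_{p\in\cP}\frac1p\Bigr). $$
\end{lemma}

\begin{proof}
By \cite[Theorem 01]{HT88}, a multiplicative function with $0\le h\le1$ satisfies
$$ \sum_{b\le B}h(b)\ll\frac B{\log B}\sum_{b\le B}\frac{h(b)}b\ll\frac B{\log B}\exp\Bigl(\sum_{p\le B}\frac{h(p)}p\Bigr). $$
Apply this to the indicator function of the integers in question.
\end{proof}

For an integer $H\ge1$, the normalized Fej\'er kernel
\begin{equation}\label{Fejer}
F_H(t)=\frac1{H+1}\sum_{|h|\le H}\Bigl(1-\frac{|h|}{H+1}\Bigr)\e(ht)
\end{equation}
is nonnegative, and $F_H(0)=1$.

\begin{lemma}[Vaaler \cite{Va85}, see also {\cite[Theorem A.6]{GK91}}]\label{Vaaler}
For every integer $H\ge1$ there are coefficients $|c_h|\le1$ such that, for all real $t$,
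$$ \Bigl|\psi(t)-\sum_{1\le|h|\le H}c_h\e(ht)\Bigr|\le F_H(t). $$
\end{lemma}

\subsection{A Common Form for the Phases}\label{Setup}

We treat all our sums at once, in the form
$$ S=\sum_{n\le N}f(n)\Theta(n). $$
In the \emph{modular case}, with $q\ge100$ and $2\le N\le q$, we put
$$ X=q,\qquad d=-q,\qquad g=\e,\qquad\Theta(n)=\e(a\overline n/q),\qquad w=\log N. $$
For $b$ prime to $q$, we let $n_b\in[0,q)$ be the integer with $bn_b\equiv a\pmod q$. We set $f(n)=\Theta(n)=0$ when $(n,q)>1$, which keeps $f$ in $\cF$. In the \emph{archimedean case}, with $x\ge100$ and $2\le N\le x/2$, we put
$$ X=x,\qquad d=1,\qquad g\in\{\e,\psi\},\qquad\Theta(n)=g(x/n),\qquad w=\log\min(N,x/N), $$
and $n_b=\lfloor x/b\rfloor$. In both cases $0\le n_b\le X$ and $e^w\le N\le X$. Throughout the paper,
$$ s=\lceil\log_2X\rceil\ge2,\qquad\text{so that}\qquad(\log X)^{1/s}\le e. $$

\begin{lemma}\label{Phase}
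\begin{itemize}
\item[(1)] If $b$ and $r$ are positive integers prime to $d$, then
$$ \Theta(br)=g\Bigl(\frac{n_b\overline d}{r}\Bigr)+O\Bigl(\frac1r\Bigr). $$
\item[(2)] Let $e^{w/2}\le B\le N$. On the integers $1\le b\le B$ prime to $d$, the map $b\mapsto n_b$ takes each value at most $2Be^{-w/2}$ times.
\end{itemize}
\end{lemma}

\begin{proof}
In the modular case $\Theta(br)=\e(n_b\overline r/q)$, and (1) follows from $n_b<q$ and the reciprocity law
$$ \frac{\overline r}{q}\equiv-\frac{\overline q}{r}+\frac1{qr}\pmod1. $$
The map in (2) is injective in this case, because $B\le q$.

In the archimedean case, the numbers $x/(br)$ and $n_b/r$ differ by less than $1/r$ and have the same integer part. This proves (1) for both choices of $g$. If $b<b'\le B$ and $n_b=n_{b'}$, then $b'-b<B^2/x$. So each value is taken at most $1+B^2/x\le Be^{-w/2}+Be^{-w}$ times.
\end{proof}

\subsection{Extraction of Prime Factors}

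Given pairwise disjoint finite sets of primes $\cP_i$, we write
$$ \omega_i(n)=\#\{p\in\cP_i:\ p\parallel n\}. $$

\begin{lemma}\label{Factor}
Let $V$ and $J$ be disjoint finite sets of indices. The contribution to $S$ of the integers $n$ with $\omega_i(n)\ge1$ for all $i\in V$ and $\omega_i(n)=0$ for all $i\in J$ equals
$$ \sum_{\substack{b\ge1\\ \omega_i(b)=0\ (i\in J)}}\alpha(b)\sum_{\substack{r:\ br\le N\\(b,r)=1}}f(r)\Theta(br),\qquad\alpha(b)=\frac{f(b)}{\prod_{i\in V}(1+\omega_i(b))}, $$
where $r$ runs through the products $\prod_{i\in V}p_i$ with $p_i\in\cP_i$.
\end{lemma}

\begin{proof}
The products $n=br$ which occur are exactly the integers described. Each has $\prod_{i\in V}\omega_i(n)$ representations. In every one of them $f(n)=f(b)f(r)$ and $\omega_i(n)=1+\omega_i(b)$ for $i\in V$.
\end{proof}

\section{Local Estimates}

\subsection{Equations in Reciprocals}

The following count is of the type used by Karatsuba.

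\begin{lemma}\label{Energy}
Let $t\ge1$ be an integer. Let $\cA_i$ $(i\in I)$ be finitely many pairwise disjoint sets of primes, and let $k_i\ge\max(t,|\cA_i|)$ be integers. Then $\cM=\prod_{i\in I}\cA_i$ satisfies
$$ E_t(\cM)\le\prod_{i\in I}(etk_i)^t. $$
Here $\cM=\{1\}$ if $I$ is empty.
\end{lemma}

\begin{proof}
If a prime $p$ divided exactly one of $m_1,\dots,m_{2t}$, the left side of \eqref{Recip} would have negative $p$-adic valuation. So in a solution, the sequence formed by the $2t$ factors from $\cA_i$ contains at most $t$ distinct primes. There are at most $\binom{k_i}{t}t^{2t}\le(etk_i)^t$ such sequences.
\end{proof}

\subsection{Estimate on One Residue Class}

\begin{definition}\label{Adm}
Let $L\ge2$, $K\ge1$ and $\theta>0$. A pair $(\cL,\cM)$ is \emph{admissible with parameters} $(L,K,\theta)$ if the following conditions hold.
\begin{itemize}
\item[(1)] $\cL$ is a set of primes in $(L,2L]$ which do not divide $d$.
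\item[(2)] $\cM$ is a finite set of positive integers prime to $d$ and to every $\ell\in\cL$, with
$$ |\cM|\le K,\qquad E_s(\cM)\le(\theta K)^{2s}. $$
\item[(3)] The least common multiple $Q$ of the elements of $\cM$ satisfies $2LQ\le e^{w/10}$.
\end{itemize}
For such a pair we write
$$ \eta=\theta+L^{-1/(2s)},\qquad\Pi=L/\log L. $$
\end{definition}

\begin{lemma}\label{OneClass}
Let $(\cL,\cM)$ be admissible. Let $(n_b)_{b\in\cC}$ be a finite family of integers in $[0,X]$, all congruent modulo $Q$, in which no value occurs more than $|\cC|/L$ times. Then, for every integer $h$ with $1\le|h|\le L$ and any coefficients $|\beta(\ell,m)|\le1$,
$$ \sum_{b\in\cC}\sum_{\ell\in\cL}\Bigl|\sum_{m\in\cM}\beta(\ell,m)\,\e\Bigl(\frac{hn_b\overline d}{\ell m}\Bigr)\Bigr|\ll\eta K\Pi|\cC|. $$
\end{lemma}

\begin{proof}
By the Chinese remainder theorem,
$$ \e\Bigl(\frac{hn_b\overline d}{\ell m}\Bigr)=\e\Bigl(\frac{hn_b\overline{dm}}{\ell}\Bigr)\,\e\Bigl(\frac{hn_b\overline{d\ell}}{m}\Bigr). $$
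The last factor is independent of $b\in\cC$, since $m\mid Q$. Let $\gamma(\ell,m)$ be its product with $\beta(\ell,m)$. For $\xi$ modulo $\ell$, put
$$ G_\ell(\xi)=\sum_{m\in\cM}\gamma(\ell,m)\,\e\Bigl(\frac{h\xi\overline{dm}}{\ell}\Bigr),\qquad\nu_\ell(\xi)=\#\{b\in\cC:\ n_b\equiv\xi\bmod\ell\}. $$
The sum to be estimated is $\sum_{\ell,\xi}\nu_\ell(\xi)|G_\ell(\xi)|$. By H\"older's inequality it is at most
\begin{equation}\label{Holder}
\Bigl(\sum_{\ell,\xi}\nu_\ell(\xi)\Bigr)^{1-\frac1s}\Bigl(\sum_{\ell,\xi}\nu_\ell(\xi)^2\Bigr)^{\frac1{2s}}\Bigl(\sum_{\ell,\xi}|G_\ell(\xi)|^{2s}\Bigr)^{\frac1{2s}}.
\end{equation}
The first sum equals $|\cL||\cC|\ll\Pi|\cC|$.

The second sum counts the triples $(b,b',\ell)$ with $\ell\mid n_b-n_{b'}$. There are at most $|\cC|^2/L$ pairs with $n_b=n_{b'}$. For any other pair there are at most $\log X/\log L$ choices of $\ell$. Therefore
\begin{equation}\label{Larger}
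\sum_{\ell,\xi}\nu_\ell(\xi)^2\ll|\cC|^2\,\Pi\,\frac{\log X}{L}.
\end{equation}

We turn to the third sum. As $\ell\nmid hdQ$, orthogonality shows that $\sum_\xi|G_\ell(\xi)|^{2s}$ is at most $\ell$ times the number of $(m_1,\dots,m_{2s})\in\cM^{2s}$ for which $\ell$ divides the integer
$$ \frac Q{m_1}+\dots+\frac Q{m_s}-\frac Q{m_{s+1}}-\dots-\frac Q{m_{2s}}. $$
This integer vanishes for $E_s(\cM)$ tuples. For the remaining ones it has absolute value at most $sQ\le X^2$, hence at most $2\log X/\log L$ prime factors in $\cL$. Thus
\begin{equation}\label{Moment}
\sum_{\ell,\xi}|G_\ell(\xi)|^{2s}\ll L\Pi K^{2s}\Bigl(\theta^{2s}+\frac{\log X}L\Bigr)\le L\Pi(\eta K)^{2s}\log X.
\end{equation}
By \eqref{Larger} and \eqref{Moment}, the product \eqref{Holder} is $\ll\eta K\Pi|\cC|(\log X)^{1/s}$, and $(\log X)^{1/s}\le e$.
\end{proof}

\subsection{Estimate for One Block}

\begin{proposition}\label{Block}
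Let $(\cL,\cM)$ be admissible. Let $e^{w/2}\le B\le N$, and let $\cB$ be a set of positive integers up to $B$ which are prime to $d$. For any coefficients $|\alpha(b)|\le1$ and $|\beta(\ell,m)|\le1$, the sum
$$ T=\sum_{\substack{b\in\cB,\ \ell\in\cL,\ m\in\cM\\ b\ell m\le N,\ (b,\ell m)=1}}\alpha(b)\beta(\ell,m)\Theta(b\ell m) $$
satisfies
$$ T\ll K\,\frac{L}{\log L}\Bigl\{|\cB|\bigl(\theta^{1/2}+L^{-1/(4s)}\bigr)+Be^{-w/5}\Bigr\}. $$
\end{proposition}

\begin{proof}
It suffices to prove that $T\ll K\Pi(\eta^{1/2}|\cB|+Be^{-w/5})$. This is trivial if $\eta\ge1/e$. So assume $\eta<1/e$. Then $L>e^{2s}\ge(\log X)^2$.

Each $b\in\cB$ has at most $\log X/\log L$ prime factors in $\cL$. Using this and Lemma \ref{Phase} (1), we drop the condition $\ell\nmid b$ and replace $\Theta(b\ell m)$ by $g(n_b\overline d/(\ell m))$. The error is
$$ \ll K\Pi|\cB|\,\frac{\log X}{L}\le K\Pi|\cB|L^{-1/2}\le K\Pi|\cB|\eta^{1/2}. $$

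Put $Z=e^{w/10}$ and $D=2Be^{-w/2}$. Partition $\cB$ into classes according to the three quantities
$$ b\bmod Q,\qquad n_b\bmod Q,\qquad\min(\lfloor N/b\rfloor,\lfloor Z\rfloor). $$
There are at most $Q^2Z$ classes. Those with fewer than $DL$ elements contain altogether at most $Q^2ZDL\le Z^3D=2Be^{-w/5}$ elements, so they contribute $O(K\Pi Be^{-w/5})$.

Let $\cC$ be any other class. By Lemma \ref{Phase} (2), the family $(n_b)_{b\in\cC}$ satisfies the hypotheses of Lemma \ref{OneClass}. Since $m\mid Q$ and $\ell m\le Z$, the conditions $(b,m)=1$ and $b\ell m\le N$ do not depend on $b\in\cC$. We absorb them into $\beta(\ell,m)$. If $g=\e$, Lemma \ref{OneClass} with $h=1$ bounds the contribution of $\cC$ by $O(\eta K\Pi|\cC|)$.

If $g=\psi$, we use Lemma \ref{Vaaler} with $H=\lfloor\eta^{-1/2}\rfloor$, noting that $1\le H\le L$. We apply Lemma \ref{OneClass} to each of the $2H$ terms of the approximating polynomial. The error of approximation is at most the sum of $F_H(n_b\overline d/(\ell m))$ over $\cC\times\cL\times\cM$. In this sum we estimate the constant term of \eqref{Fejer} trivially, and the other terms by Lemma \ref{OneClass} with $\beta=1$. The contribution of $\cC$ is therefore
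$$ \ll(H\eta+H^{-1})K\Pi|\cC|\ll\eta^{1/2}K\Pi|\cC|. $$
Summation over the classes completes the proof.
\end{proof}

\section{Proof of the Main Result}

We first prove parts (1) and (2) of Theorem \ref{MainThm}, in the notation of \S\ref{Setup}. In both parts the hypothesis says that $w\ge A\log_2X$. Fix an integer $U\ge2$ and put $\delta=U^{-2}$. We shall show that
\begin{equation}\label{Goal}
S\ll N\,\frac{(\log U)^3}{U}
\end{equation}
with an absolute implied constant, provided $A$ is large in terms of $U$. This suffices, as $U$ is arbitrary. Since $w\le\log X$, taking $A$ large also forces $X$ and $s$ to be large in terms of $U$, and we assume this from now on.

\subsection{Reduction to Blocks}\label{Reduction}

Let $y_1$ and $y_2$ be the least powers of $2$ exceeding $(\log s)^3$ and $s^3$ respectively, and let $y_3=2^{Us}$. For $i=1,2,3$ let $\cP_i$ be the set of primes in $(y_i,y_i^U]$. These sets are disjoint, and $y_3^U\le N$. By Lemma \ref{Sieve}, the integers $n\le N$ with $\omega_i(n)=0$ for some $i$ number $O(N/U)$.

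To the other integers we apply Lemma \ref{Factor} with $V=\{1,2,3\}$ and $J=\emptyset$, and we split each of the three ranges dyadically. This gives
\begin{equation}\label{Decomp}
S=\sum_{P',P,L}S(P',P,L)+O(N/U),
\end{equation}
where $P'$, $P$, $L$ run through the powers of $2$ in $[y_1,y_1^U)$, $[y_2,y_2^U)$, $[y_3,y_3^U)$ respectively, and
$$ S(P',P,L)=\sum_{P'<p'\le2P'}\ \sum_{P<p\le2P}\ \sum_{L<\ell\le2L}\ \sum_{\substack{b\le N/(\ell pp')\\(b,\ell pp')=1}}\alpha(b)f(\ell pp')\Theta(b\ell pp'). $$

\subsection{Interlude: Failure of a Single Layer of Primes}

It may seem that one prime would do in place of $m=pp'$. If $\cM$ consists of $k$ primes, Lemma \ref{Energy} gives a small $\theta$ only when $k$ is larger than $s$. Then $\log Q\gg s\log s$, and admissibility demands $w\gg\log_2X\,\log_3X$. This misses the threshold by the factor $\log_3X$. With two layers we can use only about $s/\log s$ primes $p$ and about $\log s$ primes $p'$, so that $\log Q\ll_Us$. Lemma \ref{Energy} is too weak for such sets, and we replace it by an estimate on average.

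\subsection{Equations in Reciprocals with Two Layers}

\begin{lemma}\label{TwoLayers}
Let $y_2\le P<y_2^U$. There are positive integers $k,k'$ with $k\log P\ll_Us$ and $k'\ll_U\log s$ which have the following property. For every $\cA'\subset\cP_1$ with $|\cA'|\le k'$, the average of $E_s(\cA\cA')$ over all sets $\cA$ of $k$ primes in $(P,2P]$ is at most $(4\delta kk')^{2s}$.
\end{lemma}

\begin{proof}
Take
$$ t=\Bigl\lfloor\frac{\log P}{4\log(1/\delta)}\Bigr\rfloor,\qquad k'=\lceil et\delta^{-4}\rceil,\qquad k=\Bigl\lceil\frac{12s\log(1/\delta)}{\delta\log P}\Bigr\rceil. $$
The bounds for $k$ and $k'$ hold because $\log P\ll_U\log s$. Moreover $t\ge1$ and
$$ P^{-1/2}\le\delta^{2t}\le\delta^{-2}P^{-1/2}. $$

Choose a prime $p\in(P,2P]$ uniformly at random, then choose $\xi$ modulo $p$ uniformly, and put
$$ Y=\sum_{p'\in\cA'}\e\Bigl(\frac{\xi\overline{p'}}{p}\Bigr). $$
By orthogonality, $\Ex|Y|^{2t}$ is the expected number of $2t$-tuples from $\cA'$ for which the left side of \eqref{Recip} vanishes modulo $p$. By Lemma \ref{Energy}, at most $(etk')^t\le(\delta^2k')^{2t}$ tuples solve \eqref{Recip} exactly. For any other tuple, the numerator is nonzero and at most $ty_1^{Uk'}$ in absolute value. It has $O_U((\log s)^2/\log P)$ prime factors exceeding $P$, so $p$ divides it with probability $O_U((\log s)^2/P)$. Markov's inequality and $P\ge s^3$ now give
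\begin{equation}\label{RowTail}
\Prob(|Y|>\delta k')\le\delta^{2t}+O_U\Bigl(\delta^{-2t}\frac{(\log s)^2}{P}\Bigr)\le P^{-1/3}.
\end{equation}

Let $(p_i,\xi_i,Y_i)$, $1\le i\le k$, be independent copies of $(p,\xi,Y)$. By \eqref{RowTail}, the probability that $|Y_i|>\delta k'$ for at least $\delta k$ indices is at most
$$ 2^kP^{-\delta k/3}\le P^{-\delta k/6}\le\delta^{2s}. $$
Outside this event $|\sum_iY_i|\le2\delta kk'$, and $|\sum_iY_i|\le kk'$ always. Hence
\begin{equation}\label{RowMoment}
\Ex\Bigl|\sum_{i\le k}Y_i\Bigr|^{2s}\le(4^s+1)(\delta kk')^{2s}.
\end{equation}

Suppose that $p_1,\dots,p_k$ are distinct, and let $\cA$ be the set of these primes. Put $\varepsilon_u=1$ for $u\le s$ and $\varepsilon_u=-1$ for $s<u\le2s$. The mean of $|\sum_iY_i|^{2s}$ over $\xi_1,\dots,\xi_k$ is the number of sequences $(i_u,p'_u)_{u\le2s}$ in $\{1,\dots,k\}\times\cA'$ such that
$$ \sum_{u:\,i_u=i}\frac{\varepsilon_u}{p'_u}\equiv0\pmod{p_i}\qquad(1\le i\le k). $$
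Every solution of $\sum_u\varepsilon_u/(p_{i_u}p'_u)=0$ satisfies these congruences, as one sees on multiplying the equation by $p_i$ and reducing modulo $p_i$. So this mean is at least $E_s(\cA\cA')$.

Finally, $p_1,\dots,p_k$ fail to be distinct with probability $O(k^2\log P/P)$, which is less than $1/2$ because $k\ll_Us$ and $P\ge s^3$. Conditionally on their being distinct, $\cA$ is uniformly distributed. By \eqref{RowMoment}, the average of $E_s(\cA\cA')$ is at most $2(4^s+1)(\delta kk')^{2s}\le(4\delta kk')^{2s}$.
\end{proof}

\subsection{Bound for Each Block}

Fix $P',P,L$ as in \eqref{Decomp}, and take $k,k'$ from Lemma \ref{TwoLayers}. Let $\pi_P$ be the number of primes in $(P,2P]$. Since $P'\ge(\log s)^3$, we have $k'\le P'/\log P'$. So the primes in $(P',2P']$ can be partitioned into $O(P'/(k'\log P'))$ sets $\cA'$, each of size at most $k'$. Then
\begin{equation}\label{Sampling}
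S(P',P,L)=\frac{\pi_P}{k}\sum_{\cA'}\Ex_{\cA}\,T(\cA,\cA'),
\end{equation}
where $\Ex_\cA$ is the average over the sets of $k$ primes in $(P,2P]$, and $T(\cA,\cA')$ is the part of $S(P',P,L)$ with $p\in\cA$ and $p'\in\cA'$.

Terms with $(b\ell pp',d)>1$ vanish. Hence $T(\cA,\cA')$ is a sum as in Proposition \ref{Block}, in which $\cM$ consists of the elements of $\cA\cA'$ prime to $d$, and
$$ K=kk',\qquad\theta=\frac{E_s(\cA\cA')^{1/(2s)}}{kk'},\qquad B=\frac N{P'PL}. $$
Indeed, $\log(P'PL)\ll_Us$ and
$$ \log(2LQ)\le\log(2L)+k\log(2P)+k'\log(2P')\ll_Us, $$
so that $2LQ\le e^{w/10}$ and $B\ge e^{w/2}$ when $A$ is large. By Lemma \ref{TwoLayers} and H\"older's inequality,
$$ \Ex_\cA\,\theta^{1/2}\le(\Ex_\cA\,\theta^{2s})^{1/(4s)}\le2\delta^{1/2}=2/U. $$
Also $L^{-1/(4s)}\le2^{-U/4}\ll1/U$ and $e^{-w/5}\le1/U$. Proposition \ref{Block} and \eqref{Sampling} therefore give
$$ S(P',P,L)\ll\frac{N}{U\log P'\log P\log L}. $$
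The sum of $1/\log y$ over the powers of two $y\in[y_i,y_i^U)$ is $O(\log U)$ for each $i$. So \eqref{Goal} follows from \eqref{Decomp}, and parts (1) and (2) of Theorem \ref{MainThm} are proved.

\subsection{Sharpness of the Range}

Fix $A\ge1$, let $q$ be a large prime and let $1\le N\le(\log q)^A$. Put $y=\sqrt{\log q}$, and let $M$ be the least common multiple of the integers $n\le N$ with no prime factor exceeding $y$. Then $M\le N^y\le q^{1/2}$. Since $y\ge N^{1/(2A)}$, Dickman's theorem \cite[Chapter III.5]{Te15} shows that at least $c_0N$ integers $n\le N$ divide $M$, for some $c_0=c_0(A)>0$.

Fix $H=\lceil4/c_0\rceil$. If $n\mid M$, then $M\overline n/q$ is congruent modulo $1$ to $M/(nq)\le q^{-1/2}$. Hence $F_H(M\overline n/q)\ge1/2$ for these $n$ when $q$ is large. As $F_H\ge0$, we obtain
$$ \frac1{H+1}\sum_{|h|\le H}\Bigl(1-\frac{|h|}{H+1}\Bigr)\sum_{n\le N}\e\Bigl(\frac{hM\overline n}{q}\Bigr)\ge\frac{c_0N}2. $$
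The term $h=0$ contributes at most $c_0N/4$, and the weights of the other terms add up to less than $1$. So $|S(hM,q;N)|\ge c_0N/4$ for some $h$ with $1\le|h|\le H$. Here $q\nmid hM$, since $0<|hM|<q$. This completes the proof of Theorem \ref{MainThm}.

\section{Complement: The Quantitative Estimate}

We now prove Theorem \ref{QuantThm}. In the notation of \S\ref{Setup} it asserts that
\begin{equation}\label{QuantGoal}
S\ll N\,\frac{s\log s}{w}.
\end{equation}
We may assume that $w\ge C_0s\log s$ for a large absolute constant $C_0$, since \eqref{QuantGoal} is trivial otherwise. This time we extract one prime factor from each of many ranges, and every factor contributes to the saving. The symbols $\cP_i$ and $\omega_i$ are given a new meaning.

\subsection{Choice of the Ranges}

For $i\ge1$ let $\cP_i$ be the set of primes in $(2^{2^{i-1}},2^{2^i}]$. This interval is a union of dyadic intervals $(P,2P]$, and
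\begin{equation}\label{BinMass}
\sum_{p\in\cP_i}\frac1p=\log2+O(2^{-i}),\qquad\sum_{P}\frac1{\log P}\ll1,
\end{equation}
where $P$ runs through the left endpoints of those intervals. We define four integers:
\begin{itemize}
\item $i_0$ is the least with $2^{2^{i_0-2}}\ge s$, so that $2^{i_0}\asymp\log s$;
\item $i_1$ is the greatest with $2^{i_1}\le w/(50s)$;
\item $i_2$ is the greatest with $2^{i_2}\le w/20$;
\item $j_0$ is the least with $2^{j_0}\ge C_1s\log s$.
\end{itemize}
Here $C_1$ is a large absolute constant chosen in \S\ref{Summation}, and $C_0$ is large in terms of $C_1$. Then $2\le i_0\le i_1\le i_2$ and $i_0\le j_0<i_2$. For $i_0\le i\le i_1$ put
$$ k_i=\bigl\lfloor s\min\bigl(2^{i-i_0},2^{(i_1-i)/2}\bigr)\bigr\rfloor\ge s,\qquad\theta_i=(es/k_i)^{1/2}. $$

\begin{lemma}\label{Parameters}
\begin{itemize}
\item[(1)] We have $\sum_{i_0\le i\le i_1}\theta_i^{1/2}\ll1$.
\item[(2)] We have $\sum_{i_0\le i\le i_1}k_i2^i\log2\le w/20$.
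\item[(3)] If $i_0\le i\le i_1$ and $P\ge2^{2^{i-1}}$, then $k_i\le P/\log P$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from $\theta_i\ll2^{-(i-i_0)/2}+2^{-(i_1-i)/4}$. The sum in (2) is at most
$$ s2^{i_1}\log2\sum_{u\ge0}2^{-u/2}\le\tfrac52s2^{i_1}\le w/20. $$
For (3), note that $k_i\le s2^{i-i_0}\le s^{2^{i-i_0}}\le2^{2^{i-2}}\le\sqrt P\le P/\log P$.
\end{proof}

\subsection{Estimate for Each Type of Integer}

By Lemma \ref{Sieve} and \eqref{BinMass}, the number of $n\le N$ with $\omega_i(n)=0$ for all $j_0<i\le i_2$ is
$$ \ll N2^{j_0-i_2}\ll C_1N\,\frac{s\log s}{w}. $$
This is acceptable. To every other $n\le N$ we attach its \emph{type} $(j,I)$. Here $j\in(j_0,i_2]$ is the largest index up to $i_2$ with $\omega_j(n)\ge1$, and
$$ I=\{i\in W_j:\ \omega_i(n)\ge1\},\qquad W_j=\{i:\ i_0\le i\le\min(j-1,i_1)\}. $$
Thus $n$ has type $(j,I)$ precisely when $\omega_i(n)\ge1$ for $i\in I\cup\{j\}$ and $\omega_i(n)=0$ for $i$ in
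$$ J=(W_j\setminus I)\cup\{j+1,\dots,i_2\}. $$
Let $S_{j,I}$ be the contribution of these integers to $S$.

\begin{lemma}\label{Type}
There is an absolute constant $C\ge1$, independent of $C_0$ and $C_1$, such that
$$ S_{j,I}\ll C^{|I|}N\Bigl\{2^{-|J|}\prod_{i\in I}\theta_i^{1/2}+2^{-|J|}2^{-2^j/(8s)}+e^{-w/5}\Bigr\}. $$
\end{lemma}

\begin{proof}
Apply Lemma \ref{Factor} with $V=I\cup\{j\}$. Write $r=\ell m$, where $\ell\in\cP_j$ and $m=\prod_{i\in I}p_i$. Restrict $\ell$ and the $p_i$ to dyadic intervals $(L,2L]$ and $(P_i,2P_i]$. Since $\log(2L)\le2^{i_2}\le w/20$, Lemma \ref{Parameters} (2) shows that
$$ B=\frac{N}{L\prod_{i\in I}P_i}\ge e^{w/2}\ge2^{2^{i_2}}. $$
Only variables prime to $d$ contribute. So $b$ runs through the set $\cB$ of integers $b\le B$ prime to $d$ with $\omega_i(b)=0$ for all $i\in J$. By Lemma \ref{Sieve} and \eqref{BinMass}, $|\cB|\ll2^{-|J|}B$.

By Lemma \ref{Parameters} (3), for each $i\in I$ the primes in $(P_i,2P_i]$ not dividing $d$ can be partitioned into $O(P_i/(k_i\log P_i))$ sets of size at most $k_i$. Choose one such set $\cA_i$ for each $i\in I$, and put $\cM=\prod_{i\in I}\cA_i$. Let $\cL$ be the set of primes in $(L,2L]$ not dividing $d$. Lemma \ref{Parameters} (2) gives $\log Q\le w/20$. Together with Lemma \ref{Energy}, this shows that $(\cL,\cM)$ is admissible with
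$$ K=\prod_{i\in I}k_i,\qquad\theta=\prod_{i\in I}\theta_i. $$
We apply Proposition \ref{Block} and sum over the choices of the $\cA_i$. For some absolute $C'\ge1$, the given dyadic intervals contribute
$$ \ll\frac{(C')^{|I|}N}{\log L\prod_{i\in I}\log P_i}\Bigl\{2^{-|J|}\bigl(\theta^{1/2}+L^{-1/(4s)}\bigr)+e^{-w/5}\Bigr\}. $$
It remains to use $L\ge2^{2^{j-1}}$ and to sum over the dyadic intervals by \eqref{BinMass}.
\end{proof}

\subsection{Summation over the Types}\label{Summation}

We sum the three terms of Lemma \ref{Type} separately over $j_0<j\le i_2$ and $I\subset W_j$, leaving out the factor $N$.

For the first term, we have $|J|=i_2-j+|W_j|-|I|$ and $|W_j|\ge\min(j,i_1)-i_0$. By Lemma \ref{Parameters} (1),
$$ \sum_{I\subset W_j}C^{|I|}2^{-|J|}\prod_{i\in I}\theta_i^{1/2}=2^{j-i_2-|W_j|}\prod_{i\in W_j}\bigl(1+2C\theta_i^{1/2}\bigr)\ll2^{i_0-i_2}\,2^{j-\min(j,i_1)}. $$
The sum over $j$ is
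$$ \ll2^{i_0-i_2}\bigl(i_1+2^{i_2-i_1}\bigr)\ll\frac{\log s}{w}\,(\log w+s)\ll\frac{s\log s}{w}, $$
because $w\le\log X$.

For the second term, there are at most $2^j$ sets $I$, and each has $|I|\le j$ and $|J|\ge i_2-j$. The total is therefore at most
$$ 2^{-i_2}\sum_{j>j_0}(4C)^j\,2^{-2^j/(8s)}. $$
For $j>j_0$ we have $2^j/j\ge2^{j_0}/j_0\gg C_1s/\log C_1$. We choose $C_1$ so large that this implies $2^{-2^j/(8s)}\le(8C)^{-j}$. The total is then $\ll2^{-i_2}\ll1/w$.

The third term contributes at most $i_2(2C)^{i_2}e^{-w/5}\ll1/w$, since $2^{i_2}\le w$. This proves \eqref{QuantGoal}, and with it Theorem \ref{QuantThm}.

\begin{remark}
In the first term, the types with $I=\emptyset$ are estimated trivially. They include products of two large primes of very different sizes. The sum of the reciprocals of such products up to $x$ has order $(\log_2x)^2$. To lower the exponent $2$ in Corollary \ref{WalfiszCor} along these lines, one would need cancellation over these integers, which Proposition \ref{Block} does not provide.
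\end{remark}

\end{document}
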